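\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{Theorem}{Theorem}
\renewcommand{\theTheorem}{\Alph{Theorem}}
\newcommand{\R}{\mathbb R}
\newcommand{\pt}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\vt}{\vartheta}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\bt}{\mathbf t}
\newcommand{\be}{\mathbf e}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Lin-Ni's conjecture without symmetry]{On Lin-Ni's conjecture: infinitely many solutions in domains without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $\mu>0$, the critical Neumann problem of Lin and Ni has infinitely many positive solutions in every smooth bounded domain of dimension four or five, and in every smooth bounded convex domain of dimension at least six. In particular, Lin-Ni's conjecture holds in a convex domain if and only if the dimension is three.
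\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge3$, be a smooth bounded domain and let $\mu>0$. We study the problem
\begin{equation}\label{P}
\Delta u-\mu u+u^{\frac{n+2}{n-2}}=0,\quad u>0\ \text{ in }\Omega,\qquad \frac{\pt u}{\pt\nu}=0\ \text{ on }\pt\Omega .
\end{equation}
It is the critical case of an equation for steady states of the Keller-Segel model and of the shadow Gierer-Meinhardt system. For subcritical exponents and small $\mu$, Lin, Ni and Takagi \cite{lnt} showed that all solutions are constant. This suggested the following statement.

\medskip
\noindent{\bf Lin-Ni's Conjecture \cite{ln}.} {\em If $\mu$ is small enough, every solution of \eqref{P} is constant.}
\medskip

The radial case was settled first.

\begin{Theorem}[\cite{ay1,ay2,bkp}]
In a ball and for small $\mu$, nonconstant radial solutions exist when $n=4,5,6$, and do not exist when $n=3$ or $n\ge7$.
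\end{Theorem}

Without symmetry, there are two results in favour of the conjecture.

\begin{Theorem}[\cite{z,wx}, \cite{drw}]\label{B}
The conjecture holds in convex domains of $\R^3$. If $n=3$ or $n\geq7$ and $\pt\Omega$ has positive mean curvature, it holds among solutions satisfying a given energy bound.
\end{Theorem}

Counterexamples in arbitrary domains are due to Rey and Wei for $n=5$, and to Wei, Xu and Yang for $n=4,6$.

\begin{Theorem}[\cite{rw}, \cite{wxy}]\label{C}
If $n=5$ and $\mu<\mu_0(\Omega,N)$, there is a solution with $N$ interior bubbles. If $n=4$ or $6$ and $\mu<\mu_0(\Omega)$, there is a solution with one interior bubble.
\end{Theorem}

For fixed $\mu$, Wang, Wei and Yan found infinitely many solutions by arranging bubbles on a circle.

\begin{Theorem}[\cite{wwy,wwy2}]\label{D}
Let $n\ge4$, and let $\Omega$ be invariant under the rotations of the $(y_1,y_2)$-plane and under the reflections $y_i\mapsto-y_i$, $i\ge3$. Then for every $\mu>0$ there are solutions of arbitrarily large energy.
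\end{Theorem}

Related constructions on spheres \cite{cwy,vw} also use symmetry. Theorem \ref{C} thus needs $\mu$ to be small and provides finitely many solutions for each $\mu$, while Theorem \ref{D} needs a domain of revolution. We remove both restrictions. When $n\ge6$ we assume that $\Omega$ has a chord of locally extremal length, in the following sense.

\medskip
\noindent$(H)$ There are $L_0>0$ and a nonempty compact set $\cC\subset\pt\Omega\times\pt\Omega$ such that, for $(P,Q)\in\cC$, the open segment from $P$ to $Q$ lies in $\Omega$ and has length $L_0$. Moreover, either $|P-Q|<L_0$ for all $(P,Q)\in(\pt\Omega\times\pt\Omega)\setminus\cC$ near $\cC$, or $|P-Q|>L_0$ for all such pairs.
\medskip

Every convex domain satisfies $(H)$: take for $\cC$ the set of its diameters. So does every domain with disconnected boundary: take the shortest segments from one boundary component to the union of the others.

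\medskip
\noindent{\bf Main Theorem.} {\em Let $n\ge4$ and let $\mu>0$ be arbitrary. If $n=4,5$, let $\Omega$ be any smooth bounded domain. If $n\geq6$, assume in addition that $\Omega$ is convex or, more generally, satisfies $(H)$. Then \eqref{P} has a solution with $N$ interior bubbles for every large integer $N$. In particular, it has infinitely many solutions, and their energies are unbounded.}
\medskip

Together with Theorem \ref{B}, this settles the conjecture for convex domains.

\begin{corollary}
Lin-Ni's conjecture is true in a smooth bounded convex domain of $\R^n$ if and only if $n=3$.
\end{corollary}

For $n\ge7$, it follows that there is no convex domain in which the energy bound of Theorem \ref{B} can be dropped. We do not know whether $(H)$ can be removed when $n\ge6$. For six-dimensional domains violating $(H)$, we add nothing to Theorem \ref{C}.

Some notation is needed to describe the solutions. Put
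\[
a=\frac{n-2}2,\quad p=\frac{n+2}{n-2},\quad c_n=(n-2)|S^{n-1}|,\quad f(u)=n(n-2)u_+^p,\quad F(u)=\int_0^uf .
\]
After multiplying $u$ by a constant, \eqref{P} becomes
\begin{equation}\label{P2}
S[u]:=-\Delta u+\mu u-f(u)=0,\quad u>0\ \text{ in }\Omega,\qquad \pt_\nu u=0\ \text{ on }\pt\Omega,
\end{equation}
with energy $J[u]=\int_\Omega(\frac12|\nabla u|^2+\frac\mu2u^2-F(u))$. Let $\la z\ra=(1+|z|^2)^{1/2}$. The bubbles
\[
U(z)=\la z\ra^{-2a},\qquad U_{\delta,x}(y)=\delta^{-a}U\Big(\frac{y-x}\delta\Big)
\]
solve $-\Delta u=f(u)$ in $\R^n$. We write $\mathcal G=(-\Delta+\mu)^{-1}$, with the Neumann condition, and
\[
\beta=\frac{\mu|S^3|}{2c_4}\quad(n=4),\qquad \beta=\frac\mu{2c_n}\int_{\R^n}U^2\quad(n\ge5),\qquad \zeta=\sum_{m\ge1}m^{-2a}.
\]

\begin{theorem}\label{main}
Under the assumptions of the Main Theorem, for every large $N$ there are $x_1,\dots,x_N\in\Omega$, $\delta_1,\dots,\delta_N>0$ and a solution $u_N$ of \eqref{P2} such that, as $N\to\infty$,
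\[
u_N=(1+o(1))\sum_{j=1}^N\mathcal Gf(U_{\delta_j,x_j})\ \text{ uniformly in }\Omega,\qquad \frac1N\int_\Omega u_N^{p+1}\to\int_{\R^n}U^{p+1}.
\]

{\rm(1)} For $n=4,5$, we have $\sum_j\delta_j^a\le CN^{-1/2}$.

{\rm(2)} For $n\ge6$, there is $(P_N,Q_N)\in\cC$ such that, uniformly in $j$,
\[
x_j=P_N+\frac jN(Q_N-P_N)+o(1),\qquad \delta_j^{\,n-4}=(1+o(1))\frac\beta{a\zeta}\Big(\frac{L_0}N\Big)^{n-2}.
\]
\end{theorem}

In the absence of symmetry the reduced problem has $(n+1)N$ unknowns, and its solution depends on the dimension. For $n=4,5$, the interaction of a very small bubble with the others dominates the term $\mu u$. This forces a critical point for topological reasons, and the centers need not be located. A cutoff removes the bubbles for which the reduction may fail. For $n\ge6$ the bubbles form a chain along a chord. The Hessian of an infinite chain is invertible in terms of the scales and of the differences of consecutive centers. The conservation law for the stress tensor prevents the errors from accumulating along the chain.

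Several of the tools come from earlier work. The reduction in weighted norms follows \cite{dfm,rw,wxy}; estimates uniform in the number of bubbles appear in \cite{lwx}. That number is used as the large parameter in \cite{wy,wwy,wwy2}, and the dominance of the interaction among many bubbles is an idea of Bahri and Coron \cite{bc}. Local Pohozaev identities are combined with a reduction in \cite{pwy}. For the subcritical singularly perturbed problem, Ao, Musso and Wei \cite{amw} placed spikes along a segment orthogonal to the boundary. Fourier analysis of rings of peaks is used in \cite{dwy,mw}. Our two flow arguments are instances of Wa\.zewski's retraction principle; compare the critical point lemma of \cite{tv}.

Section 2 introduces the approximate solutions. Sections 3 and 4 solve the linear and the nonlinear projected problems, and Section 5 expands the reduced energy. Theorem \ref{main} is proved in Section 6. Two lemmas on chains are proved in the Appendix.

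\section{Approximate bubble solutions}

Define the symmetric Green's function $G$ by $\mathcal Gh=c_n^{-1}\int_\Omega G(\cdot,y)h(y)\,dy$. We use the standard bounds
\begin{equation}\label{G}
C^{-1}|x-y|^{-2a}\le G(x,y)\le C|x-y|^{-2a},\qquad|\nabla G(x,y)|\le C|x-y|^{-2a-1}.
\end{equation}
The first two follow by integrating the two-sided Gaussian bounds for the Neumann heat kernel \cite{gs} against $e^{-\mu t}$. The last one then follows from local elliptic estimates.

\begin{lemma}\label{green}
Let $r_k\to0$ and $y_k\in\overline\Omega$, and suppose that $(\Omega-y_k)/r_k$ converges to $\Omega_\infty$, which is $\R^n$ or a half-space. Then, locally uniformly for $z\ne z'$ in $\Omega_\infty$, the function $r_k^{2a}G(y_k+r_kz,y_k+r_kz')$ converges to $|z-z'|^{-2a}$ in the first case and to $|z-z'|^{-2a}+|z-z'^*|^{-2a}$ in the second. Here $z'^*$ is the mirror image of $z'$ in $\pt\Omega_\infty$.
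\end{lemma}

\begin{proof}
By \eqref{G}, subsequences converge. Each limit is a Neumann Green's function of $-\Delta$ in $\Omega_\infty$ which vanishes at infinity. Reflection and Liouville's theorem identify it.
\end{proof}

For small $\delta>0$ set
\[
A(\delta)=\begin{cases}\delta^2|\ln\delta|,&n=4,\\ \delta^2,&n\ge5,\end{cases}\qquad \ell(\delta)=\delta A(\delta)^{-\frac1{2a}},\qquad s=\frac{4a}5 .
\]
The function $\ell$ is increasing, and $\ell(\delta)\to0$, $\ell(\delta)/\delta\to\infty$ as $\delta\to0$. Fix $K\ge1$. A configuration $X=(x,\delta)\in\Omega^N\times(0,\infty)^N$, with $r_{ij}=|x_i-x_j|$, is called {\em $\vt$-admissible} if for every $i$
\begin{gather}
\delta_i<\vt,\qquad \dist(x_i,\pt\Omega)>\ell(\delta_i)/K,\qquad r_{ij}>\ell(\delta_i)/K\quad(j\ne i),\label{A1}\\
\sum_{j\ne i}(\delta_j/r_{ij})^s<\vt.\label{A2}
\end{gather}
The scales need not be comparable. Admissibility is preserved when scales are decreased or bubbles are deleted. In Sections 2--5, $X$ is $\vt$-admissible with $\vt$ small, and $C$ depends only on $\Omega,\mu,K$. The symbol $o(1)$ refers to $\vt\to0$ and is {\em uniform in $N$, in $X$ and in all indices}.

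With $z_j=(y-x_j)/\delta_j$, put
\[
U_j=U_{\delta_j,x_j},\qquad W_j=\mathcal Gf(U_j),\qquad w_j=\la z_j\ra^{8/5}U_j^p=\delta_j^{-a-2}\la z_j\ra^{-n-2/5},
\]
and $V=\sum U_j$, $W=\sum W_j$, $w=\sum w_j$. The approximate solution is $W$, and the norms are
\[
\|\phi\|_*=\sup_\Omega|\phi|/V,\qquad\|h\|_{**}=\sup_\Omega|h|/w .
\]
Since $\la z\ra^{-n-2/5}$ is radial, bounded and integrable, Newton's theorem and \eqref{G} give
\begin{equation}\label{conv}
\int_{\R^n}|y-y'|^{-2a}w_j(y')\,dy'\le CU_j(y),\qquad\|\mathcal Gh\|_*\le C\|h\|_{**}.
\end{equation}

\begin{lemma}\label{Wj}
We have $C^{-1}U_j\le W_j\le CU_j$. Along any sequence with $\vt\to0$,
\[
\frac{W_j(y)}{U_j(y)}\to1\ \text{ if }\ \frac{|y-x_j|}{\ell(\delta_j)}\to0,\qquad
\frac{W_j(y)}{\delta_j^aG(y,x_j)}\to1\ \text{ if }\ \frac{|y-x_j|}{\delta_j}\to\infty.
\]
\end{lemma}

\begin{proof}
We have $\int_{\R^n}|y-y'|^{-2a}f(U_j(y'))\,dy'=c_nU_j(y)$ and $\int_{\R^n}f(U_j)=c_n\delta_j^a$. The two bounds follow from \eqref{G} and $B(x_j,\delta_j)\subset\Omega$. By \eqref{conv}, the complement of $B(x_j,R\delta_j)$ contributes at most $CR^{-8/5}U_j(y)$ to the integrals representing $W_j(y)$ and $U_j(y)$. For $y'$ in that ball, $G(y,y')=(1+o(1))|y-y'|^{-2a}$ in the first case, by Lemma \ref{green}. In the second case $G(y,y')=(1+o(1))G(y,x_j)$, by \eqref{G}. Now let $R\to\infty$.
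\end{proof}

\begin{lemma}\label{err}
Fix $R\ge1$. On $B(x_i,R\delta_i)$ the ratios $V/U_i$, $W/U_i$ and $w/w_i$ are $1+o(1)$. With $C$ independent of $R$,
\begin{equation}\label{Vp}
V^p\le Cw\ \text{ in }\Omega,\qquad V^p\le C(R^{-s}+\vt)^{p-1}w\ \text{ outside }\bigcup_iB(x_i,R\delta_i).
\end{equation}
Moreover $\|f(W)-\sum_jf(U_j)\|_{**}=o(1)$.
\end{lemma}

\begin{proof}
Let $x_i$ be a center nearest to $y$. Then $|y-x_j|\ge r_{ij}/2$ for $j\ne i$. As $r_{ij}\ge\max(\delta_i,\delta_j)$ and $a>s$, \eqref{A2} yields
\[
\sum_{j\ne i}\la z_j\ra^{-s}\le C\vt,\qquad\sum_{j\ne i}U_j\le C\sum_{j\ne i}r_{ij}^{-a}\Big(\frac{\delta_j}{r_{ij}}\Big)^a\le C\vt\delta_i^{-a},
\]
and in the same way $\sum_{j\ne i}w_j\le C\vt\delta_i^{-a-2}$. With Lemma \ref{Wj}, this proves the first assertion. H\"older's inequality gives $V^p\le w\,(\sum_j\la z_j\ra^{-s})^{p-1}$, whence \eqref{Vp}. Finally, $f(W)-\sum f(U_j)$ is $O(V^p)$ everywhere and $o(V^p)$ on the balls $B(x_i,R\delta_i)$. Let $\vt\to0$ and then $R\to\infty$.
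\end{proof}

\section{Finite-dimensional reduction}

Let $Y_0=aU+z\cdot\nabla U$ and $Y_l=\pt_lU$ for $1\le l\le n$. These functions span the kernel of $-\Delta-f'(U)$ in $D^{1,2}(\R^n)$, see \cite{be}. Fix a nonzero radial function $0\le\psi\in C_c^\infty(B(0,1))$, and set
\[
Z_l=\psi Y_l,\qquad Z_{il}(y)=\delta_i^{-a-2}Z_l(z_i).
\]
The matrix $(\int Z_lY_m)$ is diagonal and positive definite. Given $h$ and $t=(t_{il})$, we look for $\phi$ and $c=(c_{il})$ with
\begin{equation}\label{lin}
\begin{cases}
-\Delta\phi+\mu\phi-f'(W)\phi=h+\sum c_{il}Z_{il}&\text{in }\Omega,\\
\pt_\nu\phi=0&\text{on }\pt\Omega,\\
\int_\Omega Z_{il}\phi=t_{il}&\text{for all }i,l.
\end{cases}
\end{equation}

\begin{proposition}\label{linear}
For small $\vt$, all $h\in C(\overline\Omega)$ and all $t$, problem \eqref{lin} has a unique solution, and
\[
\|\phi\|_*+\max|c_{il}|\le C(\|h\|_{**}+\max|t_{il}|).
\]
\end{proposition}

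\begin{proof}
If the estimate fails, there is a sequence along which $\vt\to0$, $\|h\|_{**}+\max|t_{il}|\to0$ and $\|\phi\|_*+\max|c_{il}|=1$. Choose any index $i$ for each term of the sequence. By Lemma \ref{err} and elliptic estimates, a subsequence of $\delta_i^a\phi(x_i+\delta_iz)$ converges locally uniformly to a function $\phi_\infty$ with
\[
-\Delta\phi_\infty-f'(U)\phi_\infty=\sum_lc_lZ_l\ \text{ in }\R^n,\qquad|\phi_\infty|\le U,\qquad\int Z_l\phi_\infty=0,
\]
where $c_l=\lim c_{il}$. Gradient estimates give $|\nabla\phi_\infty|\le C\la z\ra^{1-n}$. Testing with $Y_l$ shows that $c_l=0$, and then $\phi_\infty=0$.

The indices were arbitrary. Hence $\max|c_{il}|\to0$, and $\phi/V\to0$ uniformly on $\bigcup_iB(x_i,R\delta_i)$ for each $R$. By \eqref{Vp}, $\|f'(W)\phi\|_{**}\to0$. Then \eqref{conv} gives $\|\phi\|_*\to0$, a contradiction.

After applying $\mathcal G$, \eqref{lin} is a compact perturbation of the identity in $C(\overline\Omega)\times\R^{(n+1)N}$. Existence therefore follows from uniqueness.
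\end{proof}

\section{Finite-dimensional reduction: a nonlinear problem}

We next solve
\begin{equation}\label{nl}
S[u]=\sum c_{il}Z_{il}\ \text{ in }\Omega,\qquad\pt_\nu u=0\ \text{ on }\pt\Omega,\qquad\int_\Omega Z_{il}u=\int_{\R^n}Z_lU .
\end{equation}
The values prescribed in the last condition do not depend on $X$. This will make the formulas of Proposition \ref{poh} exact.

\begin{proposition}\label{nonlinear}
There is $\kappa>0$ such that, for small $\vt$, problem \eqref{nl} has exactly one solution $u=u_X$ with $\|u-W\|_*\le\kappa$. It depends smoothly on $X$. Moreover $\max|c_{il}|=o(1)$ and
\begin{equation}\label{uX}
u_X=(1+o(1))W>0\ \text{ in }\overline\Omega,\qquad\frac1N\int_\Omega u_X^{p+1}=\int_{\R^n}U^{p+1}+o(1).
\end{equation}
\end{proposition}

\begin{proof}
For $\phi=u-W$, problem \eqref{nl} is \eqref{lin} with $t_{il}=\int Z_{il}(U_i-W)=o(1)$ and
\[
h=f(W)-\sum f(U_j)+\mathcal N(\phi),\qquad\mathcal N(\phi)=f(W+\phi)-f(W)-f'(W)\phi .
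\]
If $\|\phi\|_*\le\kappa$ with $\kappa$ small, then $|\phi|\le W/2$, so $|f'(W+\phi)-f'(W)|\le C\kappa V^{p-1}$. By \eqref{Vp}, on this ball
\[
\|\mathcal N(\phi_1)-\mathcal N(\phi_2)\|_{**}\le C\kappa\|\phi_1-\phi_2\|_*.
\]
Lemma \ref{err}, Proposition \ref{linear} and the contraction principle give a unique solution in the ball, and $\|\phi\|_*+\max|c_{il}|=o(1)$. The linearization at this solution is invertible by the same estimate. Since $f$ is smooth on $(0,\infty)$, the implicit function theorem gives smooth dependence on $X$.

Each ball $B(x_i,R\delta_i)$ contributes $\int_{B(0,R)}U^{p+1}+o(1)$ to $\int u_X^{p+1}$. By \eqref{Vp}, the rest of $\Omega$ contributes at most $C(R^{-s}+\vt)^{p-1}\int wV$. Using $U_i\le\delta_i^a|y-x_i|^{-2a}$ and \eqref{conv}, we find $\int wV\le C\sum_i\delta_i^aV(x_i)\le CN$. This proves \eqref{uX}.
\end{proof}

\section{Finite-dimensional reduction: reduced energy}

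Write $D_i=\delta_i\pt_{\delta_i}$, and introduce the stress tensors
\[
T_0[u]=\nabla u\otimes\nabla u-\tfrac12|\nabla u|^2\,\mathrm{Id},\qquad T[u]=T_0[u]-\big(\tfrac\mu2u^2-F(u)\big)\mathrm{Id}.
\]
Then $\operatorname{div}T[u]=-S[u]\nabla u$. If $v=|z|^{-2a}+h$, with $h$ harmonic near a closed ball $B$ centered at $0$, then
\begin{equation}\label{res}
\int_{\pt B}T_0[v]\nu=-c_n\nabla h(0),\qquad\int_{\pt B}\big(z\cdot T_0[v]\nu+av\pt_\nu v\big)=-ac_nh(0).
\end{equation}
Indeed, both integrals are independent of the radius, and one lets the radius tend to zero.

\begin{proposition}\label{poh}
Let $u=u_X$. Let $B\Subset\Omega$ be a ball centered at $x_i$ which contains $B(x_i,\delta_i)$ and meets no other $B(x_j,\delta_j)$. Then
\begin{align}
\nabla_{x_i}J[u_X]&=\int_{\pt B}T[u]\nu,\label{px}\\
D_iJ[u_X]&=\mu\int_Bu^2+\int_{\pt B}\big((y-x_i)\cdot T[u]\nu+au\pt_\nu u\big).\label{pd}
\end{align}
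If $X$ is a critical point of $X\mapsto J[u_X]$, then $u_X$ solves \eqref{P2}.
\end{proposition}

\begin{proof}
Let $\pt$ be a derivative with respect to $x_i$ or $\delta_i$. Differentiating the last condition in \eqref{nl}, we obtain
\[
\pt J[u_X]=\sum_{j,l}c_{jl}\int Z_{jl}\,\pt u=-\sum_lc_{il}\int u\,\pt Z_{il}.
\]
Now $\nabla_{x_i}Z_{il}=-\nabla Z_{il}$ and $D_iZ_{il}=-(a+2)Z_{il}-(y-x_i)\cdot\nabla Z_{il}$. Integration by parts gives
\begin{equation}\label{ex}
\nabla_{x_i}J[u_X]=-\int_BS[u]\nabla u,\qquad D_iJ[u_X]=-\int_BS[u]\big(au+(y-x_i)\cdot\nabla u\big).
\end{equation}
The divergence theorem and the identity $nF(u)=auf(u)$ turn these into \eqref{px} and \eqref{pd}.

By \eqref{uX} and elliptic estimates, $\delta_i^au(x_i+\delta_iz)=U+o(1)$ in $C^1(B(0,1))$. At a critical point, \eqref{ex} therefore reads $\sum_lc_{il}\int Z_l(Y_m+o(1))=0$ for $0\le m\le n$. Hence all $c_{il}$ vanish.
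\end{proof}

Fix a smooth positive function $M$ on $\Omega$ which equals $(2\dist(\cdot,\pt\Omega))^{-2a}$ near $\pt\Omega$. Put $M_{ii}=M(x_i)$, and $M_{ij}=G(x_i,x_j)$ for $i\ne j$. All these numbers are bounded below by some $c_0=c_0(\Omega,\mu)>0$. Define
\[
E_i=\sum_jM_{ij}\delta_i^a\delta_j^a,\qquad I_0(X)=\sum_i\Big(\beta A(\delta_i)-\frac12E_i\Big),
\]
and the reduced energy
\begin{equation}\label{I}
I(X)=c_n^{-1}\Big(J[u_{(x,\delta)}]-\lim_{t\to0}J[u_{(x,t\delta)}]\Big).
\end{equation}

\begin{proposition}\label{exp}
The limit in \eqref{I} exists and is locally constant in $X$. Moreover
\begin{align}
D_iI&=2\beta A(\delta_i)-aE_i+o(1)\big(A(\delta_i)+E_i\big),\label{DI}\\
I&=I_0+o(1)\sum_i\big(A(\delta_i)+E_i\big).\label{I0}
\end{align}
Formula \eqref{DI} also holds with $I_0$ in place of $I$.
\end{proposition}

\begin{proof}
We first prove \eqref{DI} for $c_n^{-1}D_iJ[u_X]$. It suffices to do so along a subsequence of an arbitrary sequence with $\vt\to0$. Define $r$ by
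\[
\delta_i^{2a}r^{-2a}=A(\delta_i)+E_i.
\]
Then $r\le\ell(\delta_i)\to0$. Also $r/\delta_i\to\infty$, because $E_i\to0$ by \eqref{A1} and \eqref{A2}. We apply \eqref{pd} to $B=B(x_i,r/(4K))$.

Let $v(z)=\delta_i^{-a}r^{2a}u_X(x_i+rz)$. By \eqref{uX} and Lemma \ref{Wj}, locally uniformly in $0<|z|<1/(2K)$,
\[
v(z)=(1+o(1))\,r^{2a}\sum_j(\delta_j/\delta_i)^aG(x_i+rz,x_j).
\]
The sum of the terms with $j\ne i$ solves $\Delta h=\mu r^2h$ in $|z|<1/(2K)$. It is bounded there by $Cr^{2a}\delta_i^{-2a}E_i\le C$, in view of \eqref{G} and \eqref{A1}. The term $j=i$ is described by Lemma \ref{green}; its image part, if any, has the value $\lim r^{2a}M(x_i)$ at $0$. Along a subsequence, therefore,
\[
v\to|z|^{-2a}+h,\qquad\Delta h=0,\qquad h(0)=\lim\frac{E_i}{A(\delta_i)+E_i}.
\]
The convergence is $C^1$ away from $0$, since $-\Delta v+\mu r^2v=(\delta_i/r)^2f(v)$ there. By \eqref{res}, the boundary integral in \eqref{pd} equals $-ac_nE_i+o(A(\delta_i)+E_i)$.

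On $B$ we have $\sum_{j\ne i}U_j\le C\delta_i^ar^{-2a}$, so $u_X\le CU_i$. On $B'=B(x_i,r^{1+1/(4a)})$ the same bound and Lemma \ref{Wj} give $u_X=(1+o(1))U_i$. Furthermore $\int_{B\setminus B'}U_i^2\le Cr\delta_i^{2a}r^{-2a}$. For $n\ge5$, $\int_BU_i^2=\delta_i^2(\int U^2+o(1))$. For $n=4$,
\[
\int_BU_i^2=|S^3|\delta_i^2\Big(\ln\frac r{\delta_i}+O(1)\Big)=|S^3|A(\delta_i)+o(\delta_i^2r^{-2}).
\]
Thus $\mu\int_Bu_X^2=2c_n\beta A(\delta_i)+o(A(\delta_i)+E_i)$, as required.

Apply this estimate at $(x,t\delta)$, sum over $i$, and integrate against $dt/t$ on $(0,1)$. This shows that the limit in \eqref{I} exists and that \eqref{I0} holds. As $t\to0$, the gradient of $(x,\delta)\mapsto J[u_{(x,t\delta)}]$ tends to zero locally uniformly. For the $\delta$-derivatives this follows from the estimate just proved. For the $x$-derivatives it follows from \eqref{px} on fixed spheres, where $u_{(x,t\delta)}=O(t^a)$ in $C^1$. So the limit is locally constant, and \eqref{DI} follows. The assertion about $I_0$ is a direct computation.
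\end{proof}

We shall need to let bubbles disappear. We allow $\delta_i=0$ in \eqref{A1} and \eqref{A2}, with $\ell(0)=0$. In that case $u_X$, $I$ and $I_0$ are defined by deleting the corresponding bubbles, and are zero if none is left.

\begin{lemma}\label{face}
For fixed $N$, the function $(x,\lambda)\mapsto I(x,\lambda_1^2,\dots,\lambda_N^2)$ is of class $C^1$ on the open subset of $\Omega^N\times\R^N$ where its argument is $\vt$-admissible. Its $\lambda_i$-derivative vanishes where $\lambda_i=0$. The same holds for $I_0$.
\end{lemma}

\begin{proof}
Let $X_k\to X$ in this set. Away from the centers whose scale vanishes in $X$, a subsequence of $u_{X_k}$ converges in $C^1_{loc}$, and the multipliers converge. The limit $u$ satisfies $|u-W|\le\kappa V$, with $W$ and $V$ formed from $X$. In particular it is bounded, so those centers are removable singularities and $u$ solves \eqref{nl} for $X$. By uniqueness, $u=u_X$.

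Formulas \eqref{px} and \eqref{pd}, on fixed spheres, now show that $\nabla_{x_i}I$ extends continuously from the set where all scales are positive, and that $D_iI$ is continuous wherever $\delta_i>0$. By \eqref{DI}, $D_iI=O(\delta_i)$ locally uniformly, so the $\lambda_i$-derivative is $O(|\lambda_i|)$. Finally,
\[
I(X)=\int_0^1\sum_i(D_iI)(x,t\delta)\,\frac{dt}t
\]
is continuous by dominated convergence. A continuous function whose gradient extends continuously across the hyperplanes $\lambda_i=0$ is $C^1$. For $I_0$ the claim is clear from its definition.
\end{proof}

\section{Proof of Theorem \ref{main}}

By Propositions \ref{nonlinear}, \ref{poh} and \ref{exp}, it suffices to find critical points of $I$ which have the properties in (1) or (2) and are $\vt_N$-admissible, with $K$ fixed and $\vt_N\to0$. From now on $o(1)$ refers to $N\to\infty$.

\subsection{The case $n=4,5$}
Put
\[
q_i=\delta_i^a,\qquad|q|=\sum_iq_i,\qquad\rho_i=\frac{E_i}{A(\delta_i)},\qquad\rho_*=\frac{2\beta}a,\qquad\alpha_N=\Big(\frac{2\rho_*}{c_0}\Big)^{3/2}N^{-1/2}.
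\]
We work in the open set
\[
\mathcal D=\{(x,\delta):\ x_i\in\Omega\text{ distinct},\ \delta_i>0,\ |q|<2\alpha_N\}.
\]
The dimension enters through the following fact: for small $\delta$, the function $A(\delta)/\delta^a$ is increasing and at most $\delta^{a/3}$. In particular,
\begin{equation}\label{rho}
\rho_i\ge c_0|q|\,q_i^{-1/3}\quad\text{in }\mathcal D.
\end{equation}

\smallskip
\noindent{\em Step 1. For $X\in\mathcal D$, the bubbles with $\rho_i<5\rho_*$ form a $\vt_N$-admissible configuration, with $K$ independent of $N$ and $\vt_N\to0$.}

Let $i\ne j$ be two such indices. By \eqref{G},
\[
q_jr_{ij}^{-2a}\le CA(\delta_i)/\delta_i^a,\qquad q_ir_{ij}^{-2a}\le CA(\delta_j)/\delta_j^a.
\]
Use the first inequality if $\delta_j\ge\delta_i$, and the second, with the monotonicity above, if $\delta_j<\delta_i$. In both cases $\delta_i^{2a}r_{ij}^{-2a}\le CA(\delta_i)$. We also have $\delta_i^{2a}M(x_i)\le CA(\delta_i)$. This proves \eqref{A1}. By H\"older's inequality,
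\[
\sum_{j\ne i}\Big(\frac{\delta_j}{r_{ij}}\Big)^s\le\Big(\sum_{j\ne i}q_jr_{ij}^{-2a}\Big)^{\frac25}\Big(\sum_jq_j^{2/3}\Big)^{\frac35}\le Cq_i^{\frac2{15}}\big(N^{1/3}|q|^{2/3}\big)^{\frac35}\le CN^{-\frac1{15}},
\]
which proves \eqref{A2}.

\smallskip
\noindent{\em Step 2. A modified energy.}
Fix a smooth $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,3\rho_*]$ and $\chi=0$ on $[4\rho_*,\infty)$. Define
\[
\tilde\delta_j=\chi(\rho_j)^2\delta_j,\qquad\tilde I(x,\delta)=I_0(x,\delta)+(I-I_0)(x,\tilde\delta).
\]
Near a given point of $\mathcal D$, only the indices with $\rho_j<5\rho_*$ at that point can have $\tilde\delta_j\ne0$. By Step 1 and Lemma \ref{face}, with $\lambda_j=\chi(\rho_j)\sqrt{\delta_j}$, we have $\tilde I\in C^1(\mathcal D)$.

Since $A(\delta)/\delta$ is increasing and $a\ge1$,
\[
A(\tilde\delta_j)+E_j(x,\tilde\delta)\le C\chi(\rho_j)^2A(\delta_j).
\]
Hence \eqref{I0} gives, for large $N$,
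\begin{equation}\label{two}
\frac\beta2\sum_iA(\delta_i)-\frac12\sum_iE_i\le\tilde I\le2\beta\sum_iA(\delta_i)-\frac12\sum_iE_i.
\end{equation}
Likewise, $(D_j(I-I_0))(x,\tilde\delta)=o(1)\chi(\rho_j)^2A(\delta_j)$ by \eqref{DI}. Where $\tilde\delta_j>0$ we have
\[
D_i\ln\tilde\delta_j=\mathbf 1_{i=j}+2\frac{\chi'(\rho_j)}{\chi(\rho_j)}D_i\rho_j.
\]
Also $A(\delta_j)D_i\rho_j=aM_{ij}q_iq_j$ for $j\ne i$, and $A(\delta_i)|D_i\rho_i|\le CE_i$. Summing over $j$ in the chain rule, we get $D_i(\tilde I-I_0)=o(1)(A(\delta_i)+E_i)$. Thus, uniformly in $\mathcal D$,
\[
D_i\tilde I=aA(\delta_i)\big(\rho_*-\rho_i+o(1)(1+\rho_i)\big).
\]
For large $N$ it follows that
\begin{equation}\label{sign}
\pt\tilde I/\pt q_i<0\quad\text{whenever }\rho_i\ge2\rho_* .
\end{equation}
At a critical point of $\tilde I$ all the $\rho_i$ are therefore less than $2\rho_*$. Such a point is admissible, and $\tilde I=I$ near it. It remains to find one.

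\smallskip
\noindent{\em Step 3. Existence of a critical point.}
Fix a large $N$, and any $x^0\in\Omega^N$ with distinct entries. When $x=x^0$ and $|q|\to0$, we have $\sum E_i=O(|q|^2)$, whereas $|q|^{-2}\sum A(\delta_i)\to\infty$. By \eqref{two}, there are $\alpha\in(0,\alpha_N)$ and $c>0$ such that $\tilde I>c$ whenever $x=x^0$ and $|q|=\alpha$. Again by \eqref{two}, there is $\alpha'>0$ such that $|q|\ge\alpha'$ on $\{\tilde I\ge c\}$. Choose $0<\varepsilon<\alpha'/N$ with $c_0\alpha'\varepsilon^{-1/3}\ge2\rho_*$, and set
\[
\mathcal K=\{X\in\mathcal D:\ \tilde I\ge c,\ |q|\le\alpha_N,\ q_i\ge\varepsilon\text{ for all }i\}.
\]
By \eqref{two}, all $M_{ij}$ are bounded on $\mathcal K$. The centers thus stay away from each other and from $\pt\Omega$, and $\mathcal K$ is compact.

Suppose that $\tilde I$ has no critical point in $\mathcal K$. We claim that there is a smooth vector field $Y$ near $\mathcal K$ such that, on $\mathcal K$,
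\[
Y\tilde I>0,\qquad Yq_i<0\ \text{ where }q_i=\varepsilon,\qquad Y|q|<0\ \text{ where }|q|=\alpha_N.
\]
By \eqref{rho}, $\rho_i\ge2\rho_*$ if $q_i=\varepsilon$. The same is true if $|q|=\alpha_N$ and $q_i=\min_jq_j\le\alpha_N/N$. At a point where one of these constraints is active, \eqref{sign} shows that the vector $-\sum_{\rho_i\ge2\rho_*}\pt/\pt q_i$ satisfies all the requirements. At any other point we take the gradient of $\tilde I$. A vector that works at a point also works nearby, and the requirements are convex. A partition of unity proves the claim.

Follow the flow of $Y$ from the simplex
\[
\Sigma=\{x=x^0,\ |q|=\alpha,\ q_i\ge\varepsilon\text{ for all }i\}\subset\mathcal K.
\]
As $Y\tilde I$ has a positive minimum on $\mathcal K$, every trajectory leaves $\mathcal K$. It can do so only through $\{\min_iq_i=\varepsilon\}$. The flow crosses these faces transversally and outwards. So the exit point depends continuously on the initial point, and equals it on $\pt\Sigma$. Now compose the exit map with
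\[
(x,q)\mapsto(x^0,q'),\qquad q_i'=\varepsilon+(\alpha-N\varepsilon)\frac{q_i-\varepsilon}{|q|-N\varepsilon}.
\]
The result is a retraction of $\Sigma$ onto $\pt\Sigma$, which is impossible. This proves Theorem \ref{main} for $n=4,5$.

\subsection{The case $n\ge6$}
Now $a\ge2$. We write $\xi=(\xi^1,\xi^\perp)\in\R\times\R^{n-1}$ and $\be=(1,0)$. Let $\cC_r$ be the closed $r$-neighborhood of $\cC$ in $\pt\Omega\times\pt\Omega$. Let $\mathcal M_r$ be the compact set of triples $\gamma=(P,Q,\mathsf O)$, where $(P,Q)\in\cC_r$ and $\mathsf O$ is an orthogonal matrix with $\mathsf O\be=(Q-P)/|Q-P|$. Define $L,d,\bar\delta,\Lambda$ by
\begin{equation}\label{scales}
L=|P-Q|,\qquad d=L/N,\qquad\Lambda=(\bar\delta/d)^{2a},\qquad\beta\bar\delta^2=a\zeta\Lambda.
\end{equation}
Thus $\bar\delta$ is a constant multiple of $d^{a/(a-1)}$, and $\Lambda$ is a constant multiple of $d^{2a/(a-1)}$.

\smallskip
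\noindent{\em Step 1. Coordinates for chains.}
Consider $2N$-periodic sequences
\[
\omega=(\sigma_j,g_j,\tau_j)_{j\in\mathbb Z},\qquad(\sigma_j,g_j,\tau_j)\in\R\times\R\times\R^{n-1},
\]
with the scalar product $\frac12\sum_{j=1}^{2N}\omega_j\cdot\omega_j'$ and the norms
\[
|\omega|_\infty=\max_j|\omega_j|,\qquad|\omega|_1=\frac1{2N}\sum_{j=1}^{2N}|\omega_j|.
\]
Let $\cZ$ be the subspace defined by the parities
\begin{equation}\label{par}
\sigma_{1-j}=\sigma_j,\qquad g_{-j}=g_j,\qquad\tau_{-j}=-\tau_j
\end{equation}
and by $\sum_{j=1}^{2N}g_j=0$, $\sum_{j=1}^{N-1}\tau_j=0$. Let $\Pi$ be the orthogonal projection onto $\cZ$. For $\omega\in\cZ$ define points $\xi_j$, $j\in\mathbb Z$, by
\[
\xi_1=\tfrac12(1+g_0)\be,\qquad\xi_{j+1}-\xi_j=(1+g_j,\tau_j).
\]
Then $\xi_N=(N-\frac12(1+g_N))\be$. The points $\xi_{1-j}$ and $\xi_{2N+1-j}$ are the mirror images of $\xi_j$ in $\{\xi^1=0\}$ and $\{\xi^1=N\}$. The configuration $X(\gamma,\omega)$ is
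\[
x_j=P+d\,\mathsf O\xi_j,\qquad\delta_j=\bar\delta e^{\sigma_j},\qquad1\le j\le N.
\]

The chords in $\cC$ are critical for the length, so they meet $\pt\Omega$ orthogonally. By compactness there are $r_0,c_1>0$ such that, for $\gamma\in\mathcal M_{r_0}$, the chord is transversal to $\pt\Omega$ and $P+d\,\mathsf O\mathcal V\subset\Omega$, where
\[
\mathcal V=\{0<\xi^1<N,\ |\xi^\perp|\le c_1\min(\xi^1,N-\xi^1)\}.
\]
We always assume $r<r_0$ and $|\omega|_\infty<\eta_0$, with $\eta_0$ small in terms of $c_1$. Summing the increments from either end, we see that $\xi_1,\dots,\xi_N\in\mathcal V$ and
\begin{equation}\label{cone}
\dist(\xi_j,\pt\mathcal V)\ge c\min(j,N+1-j),\qquad|\xi_j^1-\xi_k^1|\ge\tfrac12|j-k|.
\end{equation}
Here $\ell(\delta_j)$ is comparable to $d$, $\bar\delta/d\to0$ and $s>1$. Hence $X(\gamma,\omega)$ is $\vt_N$-admissible with $K$ fixed and $\vt_N\to0$.

The map $(\gamma,\omega)\mapsto X$ is a submersion. Indeed, for a nearby configuration, the line through $x_1$ and $x_N$ determines $P$ and $Q$ smoothly, and a smooth choice of $\mathsf O$ then determines $\omega$. It is therefore enough to find a critical point of $I(\gamma,\omega):=I(X(\gamma,\omega))$.

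\smallskip
\noindent{\em Step 2. Comparison with the infinite chain.}
For distinct $j,k\in\mathbb Z$ put $b_{jk}=e^{a(\sigma_j+\sigma_k)}|\xi_k-\xi_j|^{-2a}$, and define
\[
\cT_i=2a\sum_{j\le i<k}b_{jk}\frac{\xi_k-\xi_j}{|\xi_k-\xi_j|^2},\qquad
\Psi(\omega)_i=\Big(2a\zeta e^{2\sigma_i}-a\sum_{k\ne i}b_{ik},\ \cT_i-2a\zeta\be\Big).
\]
The vector $\cT_i$ is the force transmitted between the $i$-th and the $(i+1)$-th bubble. The sequence $\Psi(\omega)$ has the parities \eqref{par}, and $\Psi(0)=0$. The next two lemmas are proved in the Appendix.

\begin{lemma}\label{hyp}
The operator $H=\Pi\Psi'(0)$ is symmetric and invertible on $\cZ$. Let $\Pi^\pm$ be the projections onto its positive and negative subspaces. Then $\Pi$, $\Pi^\pm$ and $|H|^{-1}$ are bounded for $|\cdot|_\infty$ and for $|\cdot|_1$, uniformly in $N$. For each of these two norms,
\[
|\Psi(\omega)-\Psi'(0)\omega|\le C|\omega|_\infty|\omega|.
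\]
\end{lemma}

\begin{lemma}\label{chain}
Uniformly in $\gamma$ and $\omega$, as $N\to\infty$,
\begin{gather}
I(\gamma,\omega)=N\Lambda\big((a-1)\zeta+O(|\omega|_1)+o(1)\big),\label{en}\\
\Lambda^{-1}\nabla_\omega I=\Pi(\Psi(\omega)+\cE),\qquad|\cE|_1=o(1).\label{gr}
\end{gather}
Moreover $|\cE|_\infty\to0$ uniformly when $N\to\infty$ and $r\to0$.
\end{lemma}

\noindent{\em Step 3. Existence of a critical point.}
Suppose first that $\cC$ is a set of local maxima in $(H)$. For $\eta,\eta'>0$ let
\[
\|\omega\|=\max\big(|\omega|_\infty/\eta,\ |\omega|_1/\eta'\big),\qquad\omega^\pm=\Pi^\pm\omega .
\]
Using any Riemannian metric for $\gamma$, consider the flow
\[
\dot\gamma=\nabla_\gamma I,\qquad\dot\omega=\Lambda^{-1}|H|^{-1}\nabla_\omega I .
\]
It strictly increases $I$ away from critical points. If $3\eta<\eta_0$ and $\|\omega\|\le3$, the two lemmas give
\[
\|\dot\omega^\pm\mp\omega^\pm\|\le C_0(\eta+\|\cE\|),
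\]
with $C_0$ independent of $N,\eta,\eta',r$. We choose the parameters in the following order.

First take $\eta<\eta_0/3$ with $C_0\eta\le\frac14$. Next take $r$ so small that $C_0|\cE|_\infty\le\eta/4$ for large $N$. On the relative boundary $\pt\cC_r$ we have $L\le L_1$ for some $L_1<L_0$. By \eqref{scales} and \eqref{en}, we can then take $\eta'$ so small that, for large $N$,
\begin{equation}\label{gap}
\sup\{I:(P,Q)\in\pt\cC_r,\ \|\omega\|\le2\}<\inf\{I:(P,Q)\in\cC,\ \|\omega\|\le2\}.
\end{equation}
Finally take $N$ so large that also $C_0|\cE|_1\le\eta'/4$. Then
\begin{equation}\label{flow}
\|\dot\omega^\pm\mp\omega^\pm\|\le\tfrac12\qquad\text{for }\gamma\in\mathcal M_r,\ \|\omega\|\le3.
\end{equation}

Assume that $I$ has no critical point in the compact set
\[
\mathcal K=\mathcal M_r\times\{\|\omega^+\|\le1,\ \|\omega^-\|\le1\}.
\]
Fix $\gamma_0$ with $(P,Q)\in\cC$, and start the flow from the ball $\{\gamma=\gamma_0,\ \omega^-=0,\ \|\omega^+\|\le1\}$. Every trajectory leaves $\mathcal K$. By \eqref{gap}, it does not reach $\pt\cC_r$ while in $\mathcal K$. By \eqref{flow} and the triangle inequality, $\|\omega^-\|$ is strictly decreasing when it is near $1$, and $\|\omega^+\|$ is strictly increasing when it is near $1$. So the trajectory exits through $\|\omega^+\|=1$, at a time depending continuously on the initial point. The value of $\omega^+$ at that time defines a retraction of a finite-dimensional ball onto its boundary. This is a contradiction.

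If $\cC$ is a set of local minima, we reverse the flow, reverse the energy comparison \eqref{gap}, and exchange the roles of $\omega^+$ and $\omega^-$.

In both cases $\eta$ and $r$ can be taken arbitrarily small. Letting them tend to zero slowly as $N\to\infty$ gives the description in (2). This completes the proof of Theorem \ref{main}, and hence of the Main Theorem. \qed

\section{Appendix: Proofs of Lemmas \ref{hyp} and \ref{chain}}

\begin{proof}[Proof of Lemma \ref{hyp}]
The formula for $\Psi$ involves only differences of the $\xi_j$, so it makes sense for every small bounded sequence $\omega$. Let $(\mathcal A_mg)_j=\frac1m\sum_{l=j}^{j+m-1}g_l$. Then
\[
b_{j,j+m}=m^{-2a}e^{a(\sigma_j+\sigma_{j+m})}\big((1+(\mathcal A_mg)_j)^2+|(\mathcal A_m\tau)_j|^2\big)^{-a}.
\]
In $\cT_i$ there are $m$ terms with $k-j=m$. Each is $m^{-2a-1}$ times a fixed smooth function of the same variables. Taylor's formula therefore bounds $|(\Psi(\omega)-\Psi'(0)\omega)_i|$ by the convolution of $(|\omega_j|^2)_j$ with a fixed summable sequence. This gives the last assertion.

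Up to a constant, $\Psi$ is the formal gradient of $a\zeta\sum e^{2\sigma_j}-\sum_{j<k}b_{jk}$. So $\Psi'(0)$ is the symmetric convolution operator whose quadratic form on $\ell^2(\mathbb Z)$ is
\[
\sum_j\Big(4a\zeta\sigma_j^2-\sum_{m\ge1}m^{-2a}\Big[a^2\big(\sigma_j+\sigma_{j+m}-2(\mathcal A_mg)_j\big)^2+2a(\mathcal A_mg)_j^2-2a|(\mathcal A_m\tau)_j|^2\Big]\Big).
\]
It preserves \eqref{par}, and it does not couple $\tau$ with $(\sigma,g)$. The projection $\Pi$ symmetrizes and subtracts averages, so it is uniformly bounded. On odd sequences $\tau$ it has norm at most $2$ for both norms.

On the $\tau$-component of $\cZ$,
\[
H=2a\Big(\mathrm{Id}+\Pi\sum_{m\ge2}m^{-2a}\mathcal A_m^*\mathcal A_m\Big).
\]
This operator is positive. Since $2(\zeta-1)<\frac15$, a Neumann series bounds its inverse in both norms.

On the $(\sigma,g)$-component, the symbol of $\Psi'(0)$ is a $2\pi$-periodic Hermitian $2\times2$ matrix $\hat H(\theta)$. It is of class $C^1$, because $\sum m^{1-2a}<\infty$. Substitute $\sigma_j=\sigma e^{\mathrm ij\theta}$ and $g_j=ge^{\mathrm i(j+1/2)\theta}$. We find that $\hat H(\theta)$ is unitarily equivalent to the matrix of the real form
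\[
\mathcal Q_\theta(\sigma,g)=4a\zeta\sigma^2-\sum_{m\ge1}m^{-2a}\big[4a^2(\mathsf c_m\sigma-\mathsf s_mg)^2+2a\mathsf s_m^2g^2\big],
\]
where
\[
\mathsf c_m=\cos\frac{m\theta}2,\qquad\mathsf s_m=\frac{\sin(m\theta/2)}{m\sin(\theta/2)}\in[-1,1].
\]
Since $\mathsf s_1=1$, we have $\mathcal Q_\theta(0,1)<0$. The quantity $|\mathsf c_m-\mathsf s_m\mathsf c_1|$ is $0$ for $m=1$, equals $\sin^2(\theta/2)$ for $m=2$, and is at most $2$ for all $m$. Consequently
\[
\frac{\mathcal Q_\theta(1,\mathsf c_1)}{2a}\ge\zeta-2a\Big(2^{-2a}+4\sum_{m\ge3}m^{-2a}\Big)\ge1-4\Big(\frac1{16}+\frac4{50}\Big)>0.
\]
Here we used that $am^{-2a}$ decreases in $a\ge2$ for $m\ge2$, and that $\sum_{m\ge3}m^{-4}<\frac1{50}$.

Thus $\hat H(\theta)$ has one positive and one negative eigenvalue for every $\theta$. Its spectral projections and $|\hat H(\theta)|^{-1}$ are $C^1$ and periodic, so their Fourier coefficients are summable. The corresponding convolutions are bounded on $2N$-periodic sequences in both norms, uniformly in $N$.

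Finally, the $(\sigma,g)$-component of $\cZ$ is the orthogonal sum of its mean-zero part and the line spanned by the constant sequence $(1,0)$. The two projections are uniformly bounded. The first summand is invariant under $\Psi'(0)$, so $H=\Psi'(0)$ there and the preceding bounds apply. On the second, $H$ is multiplication by $\mathcal Q_0(1,0)=4a\zeta(1-a)\ne0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{chain}]
Put $n_i=\min(i,N-i)$ and
\[
v(\xi)=\bar\delta^{-a}d^{2a}u_X(P+d\,\mathsf O\xi),\qquad\tilde T=T_0[v]-\Big(\frac\mu2d^2v^2-(\bar\delta/d)^2F(v)\Big)\mathrm{Id}.
\]
Outside balls of radius $o(1)$ around $\xi_1,\dots,\xi_N$, we have $-\Delta v+\mu d^2v=(\bar\delta/d)^2f(v)$ and $\operatorname{div}\tilde T=0$. By \eqref{px}, for small balls $B_j$ of fixed radius centered at $\xi_j$,
\begin{equation}\label{force}
\mathbf f_j:=\frac d\Lambda\mathsf O^T\nabla_{x_j}I=c_n^{-1}\int_{\pt B_j}\tilde T\nu .
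\end{equation}
Consider a point at distance $\varrho\ge c$ from $\{\xi_1,\dots,\xi_N\}$. There $v\le C\varrho^{1-2a}$, by \eqref{uX} and \eqref{cone}. It follows that $\varrho^2(d^2+v^{p-1})\le C$. Rescaled gradient estimates, valid up to the Neumann boundary, then give
\begin{equation}\label{decay}
|\tilde T|\le C\varrho^{-4a}.
\end{equation}

For $1\le i<N$, let $\Sigma_i$ be the section of $\mathcal V$ by the hyperplane $\xi^1=\frac12(\xi_i^1+\xi_{i+1}^1)$. With $i_0=\lfloor N/2\rfloor$, define $\bt_0,\dots,\bt_N\in\R^n$ by
\[
\bt_{i_0}=-c_n^{-1}\int_{\Sigma_{i_0}}\tilde T\be,\qquad\bt_{j-1}-\bt_j=\mathbf f_j\quad(1\le j\le N).
\]
Apply the divergence theorem in the part of $\mathcal V$ between $\Sigma_i$ and $\Sigma_{i_0}$. On its lateral boundary, $\varrho\ge c\min(\xi^1,N-\xi^1)$. By \eqref{decay}, the lateral flux is at most $C\int_{cn_i}^\infty\varrho^{-4a}\varrho^{n-2}d\varrho$. Therefore
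\begin{equation}\label{flux}
\bt_i=-c_n^{-1}\int_{\Sigma_i}\tilde T\be+O(n_i^{1-2a}),\qquad1\le i<N.
\end{equation}
In particular all the $\bt_i$ are bounded; for $i=0,N$ one also uses \eqref{force}.

Summation by parts shows that the derivative of $I/\Lambda$ in a direction $\omega'\in\cZ$ is
\[
\sum_{j=1}^N\frac{D_jI}\Lambda\sigma'_j+\sum_{j=1}^{N-1}\bt_j\cdot(g'_j,\tau'_j)+\frac12\bt_0^1g'_0+\frac12\bt_N^1g'_N .
\]
Since $g'$ has mean zero, the identity in \eqref{gr} holds with the following $\cE$. Its $\sigma$-entries are
\[
\Lambda^{-1}D_iI-2a\zeta e^{2\sigma_i}+a\sum_{k\ne i}b_{ik},\qquad1\le i\le N.
\]
Its $(g,\tau)$-entries are $\bt_i-\cT_i$ for $0\le i\le N$, with the $\tau$-part replaced by zero when $i=0,N$. It is extended by periodicity and \eqref{par}. By \eqref{cone} we have $E_i\le C\Lambda$. So by \eqref{DI} and \eqref{scales} the $\sigma$-entries equal
\begin{equation}\label{sig}
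a\Big(\sum_{k\ne i}b_{ik}-\frac{E_i}\Lambda\Big)+o(1).
\end{equation}
All entries of $\cE$ are thus bounded. We claim that the entries with index $i$ tend to zero along any sequence of data with $N\to\infty$ for which either

(a) $n_i\to\infty$, or

(b) $n_i$ is bounded and $r\to0$.

\noindent It suffices to prove this along a subsequence.

In case (a), translate $\xi_i$ to the origin and shift the indices by $i$. We may assume that $\sigma_k$ and $\xi_k$ converge for each $k\in\mathbb Z$, and we keep the same letters for the limits. By \eqref{cone}, the rescaled domains converge to $\R^n$. Lemmas \ref{green} and \ref{Wj}, together with \eqref{uX}, give
\begin{equation}\label{lim}
v\to v_\infty=\sum_{k\in\mathbb Z}e^{a\sigma_k}|\xi-\xi_k|^{-2a}
\end{equation}
in $C^1_{loc}$ away from the poles. The tails of the sums are uniformly small by \eqref{G} and \eqref{cone}. For the same reasons \eqref{sig} tends to zero. By \eqref{flux}, \eqref{decay} and dominated convergence, $\bt_i$ tends to $-c_n^{-1}\int T_0[v_\infty]\be$, the integral being taken over the whole separating hyperplane.

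To compute this integral, keep finitely many poles and apply the divergence theorem and \eqref{res} in the half-space on the left. The contributions of two poles in that half-space cancel. What remains is the sum defining $\cT_i$, restricted to the poles that were kept. The bound \eqref{decay} is uniform under this truncation, so we may let the number of poles tend to infinity. Hence $\bt_i-\cT_i\to0$.

In case (b) the two ends are treated alike, so let $i$ be fixed. Since $r\to0$, the difference between $\mathsf O\be$ and the inner normal at $P$ tends to zero. The rescaled domains therefore converge to $\{\xi^1>0\}$. The image terms in Lemma \ref{green} are exactly the terms with $k\le0$ in \eqref{lim}, and the diagonal term $M_{ii}$ accounts for $b_{i,1-i}$. So \eqref{lim} holds again, and \eqref{sig} tends to zero. By \eqref{force} and \eqref{res},
\[
\mathbf f_j-(\cT_{j-1}-\cT_j)\to0\qquad\text{for each fixed }j\ge1.
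\]
Thus $(\bt_i-\cT_i)-(\bt_R-\cT_R)\to0$ for each fixed $R$. By case (a), $\limsup|\bt_R-\cT_R|$ tends to zero as $R\to\infty$. This proves the claim.

Boundedness and case (a) give $|\cE|_1\to0$. Cases (a) and (b) together give the assertion on $|\cE|_\infty$. Lastly, \eqref{I0} and case (a) for \eqref{sig} yield
\[
\frac I{N\Lambda}=\frac1N\sum_{i=1}^N\Big(a\zeta e^{2\sigma_i}-\frac12\sum_{k\ne i}b_{ik}\Big)+o(1)=(a-1)\zeta+O(|\omega|_1)+o(1),
\]
which is \eqref{en}.
\end{proof}

\end{document}
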